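# Optimal large deviations and hole probabilities for simultaneous zeros of random holomorphic sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shiffman, Zelditch and Zrebiec proved that the zero divisor of one Gaussian section of $L^N$, on a compact Kähler manifold of dimension $m$, deviates from its mean with probability at most $\exp(-cN^{m+1})$. They asked for similar results for the simultaneous zeros of $m$ independent sections. We answer this question in every codimension, with the optimal dependence on the size of the deviation and of the hole. We also show that a Gaussian entire map $\mathbb C^m\to\mathbb C^m$ has no zero in a ball of radius $R$ with probability $\exp(-\Theta(R^{2m+2}))$. The main tool is a uniform several-variable form of Widom's inequality between singular numbers and capacity.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $m$, and let $(L,h)$ be a positive line bundle with Kähler form $\omega=c_1(L,h)$. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $s_1,\dots,s_m$ be independent standard complex Gaussian vectors in $H^0(X,L^N)$, for the $L^2$ inner product. For $1\le k\le m$ set
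$$Z_k=\{s_1=\dots=s_k=0\}.$$
For a real $C^2$ form $\phi$ of bidegree $(m-k,m-k)$ and an open set $U$, define
$$D_N(\phi)=N^{-k}\int_{Z_k}\phi-\int_X\omega^k\wedge\phi,\qquad D_N(U)=N^{-k}\int_{Z_k\cap U}\omega^{m-k}-\int_U\omega^m .$$
When $k=m$, the integral over $Z_k\cap U$ is the number of common zeros in $U$.

### The problem and previous results

For $k=1$, Shiffman, Zelditch and Zrebiec [SZZ] proved that deviations of fixed size and holes of fixed size have probability at most $e^{-cN^{m+1}}$. Their introduction ends with the following problem:

> "It would be interesting to obtain similar results for the point process of simultaneous zeros of $m$ independent sections."

Much is known for a single equation. Hole probabilities of Gaussian entire functions were estimated by Sodin–Tsirelson [ST] and Zrebiec [Zr]. Exact constants are known in several cases [Ni, Zh, WX]. Nazarov, Sodin and Volberg [NSV] proved the Jancovici–Lebowitz–Manificat law for zero counts in the plane.

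For $k\ge2$, the best deviation bound I know is that of Dinh and Sibony [DS], which has the form
$$\mathbb P(|D_N(\phi)|\ge\varepsilon)\le N^{C}e^{-c\varepsilon N}.$$
Its recent extension to vector bundles [BCLM] gives an error $O(\gamma N^{-1}\log N)$ outside an event of probability $O(N^{-\gamma})$. Variance asymptotics are due to Shiffman–Zelditch [SZ], and central limit theorems to Guo [G]. For holomorphic Gaussian maps, the local number of zeros has finite moments of all orders [GS, AL].

The case $k=1$ is linear, because the zero current is $dd^c\log|s_1|^2$ plus a fixed form. For $k\ge 2$ one must control $\log|s_k|$ on the random variety $Z_{k-1}$. On rare events this variety can be very degenerate.

### New results

We write $A\asymp B$ for $cB\le A\le CB$. Constants depend only on $(X,L,h)$ unless indicated otherwise, and $N$ is always sufficiently large.

**Theorem 1.** *Let $1\le k\le m$.*

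**(a) Smooth statistics.** *For all $\varepsilon\ge C/N$,*
$$\mathbb P\Big(\sup_{\|dd^c\phi\|_\infty\le1}|D_N(\phi)|\ge\varepsilon\Big)\le e^{-c\varepsilon N^{m+1}}.$$
*This is optimal. If $\omega^{k-1}\wedge dd^c\phi\not\equiv0$ and $C_\phi/N\le\varepsilon\le c_\phi$, then $\mathbb P(D_N(\phi)\ge\varepsilon)\ge e^{-C_\phi\varepsilon N^{m+1}}$.*

**(b) Counting statistics.** *If $\partial U$ has measure zero and $\varepsilon>0$ is fixed, then $\mathbb P(|D_N(U)|\ge\varepsilon)\le e^{-c_{U,\varepsilon}N^{m+1}}$. If $U$ is a smoothly bounded domain with $\partial U\ne\emptyset$, then, with constants depending on $U$,*
$$-\log\mathbb P(|D_N(U)|\ge\varepsilon)\asymp\varepsilon^3N^{m+1}\qquad(CN^{-1/2}\le\varepsilon\le c).$$

**(c) Holes.** *Uniformly in $x\in X$,*
$$-\log\mathbb P\big(Z_k\cap B_\omega(x,r)=\emptyset\big)\asymp(Nr^2)^{m+1}\qquad(CN^{-1/2}\le r\le c).$$

**Theorem 2.** *Let $f_1,\dots,f_k$, $1\le k\le m$, be independent copies of $\sum_{\nu\in\mathbb N^m}\xi_\nu z^\nu/\sqrt{\nu!}$, with independent standard complex Gaussian coefficients. For $R\ge C$,*
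$$-\log\mathbb P\big(f_1,\dots,f_k\text{ have no common zero in }\{|z|<R\}\big)\asymp R^{2m+2}.$$
*For $k=m$, the number $n(R)$ of common zeros in this ball satisfies*
$$\mathbb P(n(R)\ge t)\le e^{-ct^{1+1/m}}\qquad(R\ge1,\ t\ge CR^{2m}).$$

To my knowledge, all the upper bounds on probabilities in these theorems are new for $k\geq2$. We determine the order of the exponents in Theorem 1, not their limiting constants.

### The idea

Li, Queffélec and Rodríguez-Piazza [LQR] computed the decay rate of the approximation numbers of composition operators. Their lower bound has two ingredients.

1. By Widom's inequality [W], the widths of the restriction of holomorphic functions to a compact set cannot decay faster than the capacity of that set permits.
2. At exponential scale, one can pass between supremum norms and integral norms.

We apply this principle to the random set on which the system is nearly degenerate. Many ill-conditioned zeros force this set to have large capacity (Lemma 6). Large capacity forces restriction to the set to have large singular numbers (Lemma 4). The system then satisfies many nearly independent, overdetermined smallness conditions, which is improbable (Lemmas 5 and 7).

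The several-variable versions of Widom's theorem in [BN, F], and the related theorem of [BB], are asymptotic statements for a fixed set. Our set is random and depends on $N$, so we prove a uniform inequality.

## 2. Preliminaries and the main estimate

In Sections 2–4, distances, balls and covariant derivatives refer to the rescaled metric $\Omega=N\omega$. Put $dV=\Omega^m$, and let $K^r$ be the closed $r$-neighbourhood of $K$. Balls of radius $r$ have volume at most $Cr^{2m}$, and a covering argument gives $V(K^3)\le CV(K^1)$.

For $N/4\le p\le N$, give $H_p=H^0(X,L^p)$ the $L^2(dV)$ norm. This normalization does not affect zeros. For an orthonormal basis $(S_j)$ put
$$\Pi_p=\sum_j|S_j|^2,\qquad \alpha_p=p\omega+dd^c\log\Pi_p .$$
Thus $\alpha_p$ is the pull-back of the Fubini–Study form by the Kodaira map. We use four standard facts.

**(F1)** By the Tian–Catlin–Zelditch theorem [Ze], $c\le\Pi_p\le C$ and $\Omega/5\le\alpha_p\le2\Omega$.

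**(F2)** Rescaling normal coordinates gives, around each point, a chart $\{|z|<c\sqrt N\}$ in which $\Omega$ is uniformly comparable to the Euclidean metric. On it, $L^p$ has a holomorphic frame of squared norm $e^{-\varphi}$ with $|\varphi|\le C|z|^2$. The derivatives of $\varphi$ and of the metric are uniformly bounded on bounded sets. Cauchy's estimates give
$$|f(x)|^2+|\nabla f(x)|^2+|\nabla^2f(x)|^2\le C\int_{B(x,1)}|f|^2\,dV\qquad(f\in H_p).\tag{1}$$

**(F3)** The jet map $f\mapsto(f(x),\nabla f(x))$ on $H_p$ has a right inverse of norm at most $C$.

Indeed, the squared $\alpha_p$-length of a tangent vector $\xi$ is a fixed multiple of
$$\Pi_p(x)^{-1}\sup\{|\nabla_\xi f(x)|^2:\ \|f\|=1,\ f(x)=0\}.$$
By (F1), the derivative can therefore be prescribed boundedly among sections vanishing at $x$. The value is prescribed using the reproducing kernel and (1).

**(F4)** By Bertini's theorem, Gaussian sections almost surely meet transversally. By the Poincaré–Lelong formula, the expected intersection current of a fixed complex submanifold $Y$ with the divisor of a Gaussian section of $L^N$ is $[Y]\wedge\alpha_N$; see [SZ]. This formula can be iterated for independent sections. It holds for any inner product, with the corresponding Fubini–Study form.

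Write $s=(s_1,\dots,s_m)$, and let $s_0$ be one more independent Gaussian section. Put
$$\sigma(x)=\min_{|\xi|=1}|\nabla_\xi s(x)|.$$
All our upper bounds follow from the next estimate.

**Theorem 3.** *For every compact $K\subset X$,*
$$\mathbb E\exp\Big(c\sum_{x\in Z_m\cap K}\big(1+\big|\log|s_0(x)|\big|+|\log\sigma(x)|\big)\Big)\le e^{CV(K^1)} .$$
*The constants do not depend on $K$ or $N$.*

## 3. A uniform Widom inequality

Fix $p=\lfloor N/3\rfloor$. Write $\alpha=\alpha_p$ and $\alpha_u=\alpha+dd^cu$ for a function $u$. Let $e_x\in H_p$ be the unit vector, unique up to phase, such that
$$|f(x)|^2=\Pi_p(x)|\langle f,e_x\rangle|^2\qquad(f\in H_p).$$
For $\mathbf x=(x_1,\dots,x_n)$ put
$$G(\mathbf x)=\det\big(\langle e_{x_i},e_{x_j}\rangle\big)\in[0,1],\qquad G(\emptyset)=1.$$
Note that $G=0$ when $n>\dim H_p$. The maximum of $G$ over $n$-tuples in $K$ plays the role of the squared product of the first $n$ singular numbers of restriction to $K$.

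For a continuous weight $w>0$ on a compact set $K$, define
$$\Delta(K,w)=\max_{n\ge0}\ \max_{x_1,\dots,x_n\in K}G(\mathbf x)\prod_{i=1}^n w(x_i)\ \ge1 .$$

**Lemma 4.** *There is a smooth function $\psi\le0$ on $X$ such that*
$$\alpha_\psi\ge0,\qquad e^\psi\le 2/w\ \text{ on }K,\qquad\int_X(-\psi)\,\alpha_\psi^m\le C\log\Delta(K,w).$$
*The constant does not depend on $K$, $w$ or $N$.*

The proof combines the optimal design argument of Kiefer–Wolfowitz [KW] with the convexity of the Monge–Ampère energy along Bergman geodesics, as used by Donaldson [Do].

*Proof.* Let $P_x$ be the orthogonal projection onto $\mathbb Ce_x$. For a finite positive measure $\mu$ on $K$, put $T_\mu=\int wP_x\,d\mu$. The functional
$$\mu\longmapsto\log\det(I+T_\mu)-2\mu(K)$$
is weakly continuous and tends to $-\infty$ as $\mu(K)\to\infty$. Choose a maximizer $\mu$, and write $T=T_\mu$ and $\Lambda=\log\det(I+T)$.

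Comparison with the zero measure gives $2\mu(K)\le\Lambda$. Differentiating in the direction of a point mass gives
$$w(x)\langle(I+T)^{-1}e_x,e_x\rangle\le2\qquad(x\in K).\tag{2}$$
The Fredholm expansion gives
$$e^\Lambda=\sum_{n\ge0}\frac1{n!}\int G(\mathbf x)\prod_i w(x_i)\,d\mu^{\otimes n}\le\Delta(K,w)\,e^{\mu(K)}.$$
Hence $\Lambda\le2\log\Delta(K,w)$.

Diagonalize $I+T$ in an orthonormal basis $(S_j)$, with eigenvalues $e^{\lambda_j}$. Then $\lambda_j\ge0$ and $\sum\lambda_j=\Lambda$. Set
$$\psi_t=\log\Big(\Pi_p^{-1}\sum_je^{-t\lambda_j}|S_j|^2\Big),\qquad\psi=\psi_1 .$$
We have $\psi_0=0$, $\psi\le0$ and $\alpha_\psi\ge0$. Inequality (2) says that $e^\psi\le2/w$ on $K$.

Consider the energy
$$\mathcal E(t)=\frac1{m+1}\sum_{l=0}^m\int_X\psi_t\,\alpha_{\psi_t}^l\wedge\alpha^{m-l},\qquad\text{for which}\qquad \mathcal E'(t)=\int_X\dot\psi_t\,\alpha_{\psi_t}^m .$$
The form $\alpha+dd^c\psi_{\operatorname{Re}\zeta}$ is semipositive on $X\times\mathbb C$, because its local potential is the logarithm of a sum of squared moduli of holomorphic functions. The push-forward to $\mathbb C$ of its $(m+1)$-st power is $(m+1)\,dd^c\mathcal E(\operatorname{Re}\zeta)$. So $\mathcal E$ is convex. By (F1),
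$$\mathcal E(1)\ge\mathcal E'(0)=-\sum_j\lambda_j\int_X\frac{|S_j|^2}{\Pi_p}\,\alpha^m\ge-C\Lambda .$$
Every term in the definition of $\mathcal E(1)$ is nonpositive. Therefore $\int(-\psi)\alpha_\psi^m\le-(m+1)\mathcal E(1)\le C\Lambda$. ∎

The next lemma replaces the maximum by an integral. From now on put
$$b=2m+1.$$

**Lemma 5.** *Let $a\ge1$, and let $\rho:X\to(0,1]$ be $C_0$-Lipschitz. With $C$ depending also on $a$ and $C_0$,*
$$\Delta(K,4\rho^{-1/a})^a\le\sum_{n\ge0}\frac{C^n}{n!}\int_{(K^1)^n}G(\mathbf y)^a\prod_{i=1}^n\rho(y_i)^{-b}\,dV^{\otimes n}.$$

*Proof.* Put $w=4\rho^{-1/a}$ and take a maximizing tuple $\mathbf x$, of length $n$. The case $n=0$ is trivial. Deleting $x_i$ cannot increase the weighted determinant. Thus, for $j\ne i$,
$$1\le w(x_i)\operatorname{dist}\big(e_{x_i},\operatorname{span}\{e_{x_l}:l\ne i\}\big)^2\le w(x_i)\big(1-|\langle e_{x_i},e_{x_j}\rangle|^2\big)\le Cw(x_i)\,d(x_i,x_j)^2 .$$
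The last inequality holds because $\alpha\le2\Omega$, so the Kodaira map is uniformly Lipschitz. It follows that $d(x_i,x_j)\ge c\rho(x_i)$.

For small $c'>0$, the balls $B_i=B(x_i,c'\rho(x_i))$ are therefore disjoint and contained in $K^1$. Also $\rho\le2\rho(x_i)$ on $B_i$.

In the frames of (F2), the function $G(\mathbf y)\prod_i\Pi_p(y_i)e^{\varphi(y_i)}$ is a sum of squared moduli of holomorphic functions, by the Cauchy–Binet formula. Its $a$-th power is plurisubharmonic. The submean inequality in each variable gives
$$G(\mathbf x)^a\le C^n\prod_i\rho(x_i)^{-2m}\int_{B_1\times\dots\times B_n}G^a\,dV^{\otimes n}.$$
Multiplying by $\prod_i w(x_i)^a$, we obtain
$$\Delta(K,w)^a\le C^n\int_{B_1\times\dots\times B_n}G(\mathbf y)^a\prod_i\rho(y_i)^{-b}\,dV^{\otimes n}.$$
The integrand is symmetric, and the $n!$ permuted products of the balls are disjoint. This proves the lemma. ∎

## 4. Proof of Theorem 3

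### 4.1. A measure of degeneracy

Fix a smooth embedding $\iota$ of $X$ in a Euclidean space, and put
$$\kappa(x,y)=(1+N|\iota(x)-\iota(y)|^2)^{-m-1}.$$
In the rescaled metric, $\kappa\asymp(1+d(x,y)^2)^{-m-1}$, so $\int\kappa(x,y)\,dV(y)\le C$. Direct differentiation gives $|\nabla_x\kappa|+|\nabla_x^2\kappa|\le C\kappa$. Define
$$W(x)=1+C_1\sum_{j=0}^m\int_X\kappa(x,y)|s_j(y)|^2\,dV(y).$$
If the constant $C_1$ is large enough, then by (1)
$$\sum_{j=0}^m\big(|s_j|^2+|\nabla s_j|^2+|\nabla^2s_j|^2\big)\le W,\qquad|\nabla\log W|+|\nabla^2\log W|\le C.\tag{3}$$

For a compact set $E$ we can write $\int_EW\,dV=V(E)+\sum_j\langle \mathcal Ms_j,s_j\rangle$. Here $0\le \mathcal M\le CI$, and $\operatorname{tr}\mathcal M\le CV(E)$ by (F1). For small $c$ we have $\mathbb Ee^{c\langle \mathcal Ms_j,s_j\rangle}=\det(I-c\mathcal M)^{-1}\le e^{2c\operatorname{tr}\mathcal M}$. Hence
$$\mathbb E\exp\Big(c\int_EW\,dV\Big)\le e^{CV(E)}.\tag{4}$$

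Now put
$$q=|s|+\min(|s_0|,\sigma),\qquad\delta=\gamma\,q/W,$$
where $\gamma>0$ is a small constant. By (F4), almost surely $q>0$ everywhere. By (3), $q\le 2\sqrt W$, and $q$ has local Lipschitz constant at most $C\sqrt W$. For small $\gamma$, the function $\delta$ is therefore $1$-Lipschitz, and $\delta\le\frac14W^{-1/2}\le\frac14$.

At a point of $Z_m$, both $|s_0|$ and $\sigma$ lie between $\delta$ and $1/\delta$. So it suffices to prove the exponential moment bound of Theorem 3 for
$$S(K)=\sum_{x\in Z_m\cap K}\log\frac1{\delta(x)} .$$

### 4.2. Degenerate zeros force large capacity

**Lemma 6.** *For $0<\theta\le1$, almost surely $S(K)\le C_\theta\log\Delta(K^1,4\delta^{-\theta})$.*

*Proof.* Let $x\in Z_m$, and suppose $d=d(x,y)\le\delta(x)$. Since $\delta(x)\le\gamma\sigma(x)/W(x)$, Taylor's formula along a geodesic and (3) give, for small $\gamma$,
$$|s(y)|\ge\sigma(x)d-C\sqrt{W(x)}\,d^2\ge\tfrac12\sigma(x)d\ge\sqrt{W(y)}\,\delta(x)\,d.\tag{5}$$
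In particular there is no other zero within distance $\delta(x)$ of $x$. The balls $B_x=B(x,\delta(x)/2)$, $x\in Z_m$, are thus disjoint.

Put $v=\log(|s|^2/W)\le0$. By (F1) and (3), there is a constant $M\ge1$ such that
$$\beta=M\alpha-\Omega-dd^c\log W\ge0.$$
If $F$ represents $s$ in a local holomorphic frame, then
$$M\alpha+dd^cv=\beta+dd^c\log|F|^2\ge0.$$
The singularities of $v$ are isolated, so the Monge–Ampère measure $(M\alpha+dd^cv)^m$ is well defined [De, Ch. III]. It dominates $(dd^c\log|F|^2)^m$, which has mass one at each simple zero.

For $t\in\{1,2,4,\dots\}$, let $\mathcal Z_t$ be the set of $x\in Z_m\cap K$ with $t\le\log(1/\delta(x))<2t$. These sets partition $Z_m\cap K$. If $x\in\mathcal Z_t$, then (5) gives, on $\partial B_x$,
$$v\ge2\log(\delta(x)^2/2)\ge5\log\delta(x)>-10t.$$
So $v_t=\max(v,-12t)$ equals $v$ near $\partial B_x$. By Stokes' theorem,
$$\int_{B_x}(M\alpha+dd^cv_t)^m=\int_{B_x}(M\alpha+dd^cv)^m\ge1.\tag{6}$$

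Apply Lemma 4 to $K^1$ and $w=4\delta^{-\theta}$, obtaining a function $\psi$ independent of $t$. For $x\in\mathcal Z_t$ we have $\delta\le\frac32e^{-t}$ on $B_x$. Since $e^\psi\le\delta^\theta/2$, it follows that $\psi<-\theta t$ on $B_x$.

Set $\eta=\min(1/M,\theta/24)$ and $u=\eta v_t-\theta t/2$. Then
$$-\theta t\le u\le-\theta t/2,\qquad\alpha_u\ge\eta(M\alpha+dd^cv_t)\ge0 .$$
Each $B_x$ with $x\in\mathcal Z_t$ lies in $\{\psi<u\}$. Therefore
$$\eta^m\,\#\mathcal Z_t\le\int_{\{\psi<u\}}\alpha_u^m\le\int_{\{\psi<u\}}\alpha_\psi^m\le\int_{\{\psi<-\theta t/2\}}\alpha_\psi^m .$$
The first inequality follows from (6). The second is the comparison principle for bounded $\alpha$-plurisubharmonic functions [GZ].

Multiply by $2t$ and sum over dyadic $t$. This gives $S(K)\le C_\theta\int(-\psi)\alpha_\psi^m$, and Lemma 4 finishes the proof. ∎

### 4.3. Degeneracy at many points is improbable

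**Lemma 7.** *For every fixed tuple $\mathbf x$ of $n$ points with $G(\mathbf x)>0$,*
$$G(\mathbf x)^{2b}\;\mathbb E\prod_{i=1}^nq(x_i)^{-b}\le C^n .$$

*Proof.* Let $\tau_i\in(0,1]$ be the distance from $e_{x_i}$ to the span of $e_{x_1},\dots,e_{x_{i-1}}$. Then $G(\mathbf x)=\prod\tau_i^2$. Fix $i$. There is a unit vector $f\in H_p$ that vanishes at $x_1,\dots,x_{i-1}$ and satisfies $|f(x_i)|\ge c\tau_i$. By (1), $|f|+|\nabla f|\le C$ everywhere.

Let $E_i\subset H_N$ consist of the sections whose $1$-jets vanish at $x_1,\dots,x_{i-1}$. For $g\in H_{N-2p}$ we have $f^2g\in E_i$ and $\|f^2g\|\le C\|g\|$. The section $f^2g$ has a prescribed jet $(j_0,j_1)$ at $x_i$ exactly when, at that point,
$$g=f^{-2}j_0,\qquad\nabla g=f^{-2}j_1-2f^{-3}j_0\nabla f .$$
By (F3), the jet map at $x_i$, restricted to $E_i$, thus has a right inverse of norm at most $C\tau_i^{-3}$.

Condition on the projections of $s_0,\dots,s_m$ onto $E_i^\perp$. These determine $q(x_1),\dots,q(x_{i-1})$. The $m+1$ jets at $x_i$ are now independent Gaussian vectors with covariance at least $\lambda^2I$, where $\lambda=c\tau_i^3$. In law, each is $\lambda$ times a standard Gaussian vector plus an independent shift.

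Condition on the shifts as well. All components of all the jets are then independent, and for every $r>0$,
$$\mathbb P(|s(x_i)|\le r)\le C(r/\lambda)^{2m},\qquad\mathbb P(|s_0(x_i)|\le r)+\mathbb P(\sigma(x_i)\le r)\le C(r/\lambda)^2 .$$
For the bound on $\sigma$, note that $\sigma\le r$ forces some row of the $m\times m$ matrix $\nabla s(x_i)$ to lie within $Cr$ of the span of the other rows.

By independence,
$$\mathbb P(q(x_i)\le r)\le C(r/\lambda)^{2m+2}.$$
Since $b<2m+2$, the conditional expectation of $q(x_i)^{-b}$ is at most $C\tau_i^{-3b}$. Apply this successively for $i=n,n-1,\dots,1$. The expectation of the product is at most $C^nG(\mathbf x)^{-3b/2}\le C^nG(\mathbf x)^{-2b}$. ∎

### 4.4. Conclusion

Take $a=2b+b^2$. Then
$$G^a\prod_i\delta(y_i)^{-b}=\gamma^{-bn}\Big(G^{2b}\prod_iq(y_i)^{-b}\Big)\Big(G\prod_iW(y_i)^{1/b}\Big)^{b^2}.\tag{7}$$
The function $W^{-1/b}$ takes values in $(0,1]$ and is uniformly Lipschitz by (3). Apply Lemma 5 to it on $K^2$, with exponent $1$, and use $G\le1$. For all $y_1,\dots,y_n\in K^2$ this gives
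$$G(\mathbf y)\prod_iW(y_i)^{1/b}\le\exp\Big(C\int_{K^3}W\,dV\Big).\tag{8}$$

Next apply Lemma 5 on $K^1$, with $\rho=\delta$ and exponent $a$. By (7) and (8),
$$\Delta(K^1,4\delta^{-1/a})^a\le Y\exp\Big(C\int_{K^3}W\,dV\Big),$$
where
$$Y=\sum_{n\ge0}\frac{C^n}{n!}\int_{(K^2)^n}G^{2b}\prod_iq(y_i)^{-b}\,dV^{\otimes n}\ \ge1 .$$
Lemma 7 gives $\mathbb EY\le e^{CV(K^2)}$. Lemma 6 with $\theta=1/a$ gives
$$S(K)\le C\log Y+C\int_{K^3}W\,dV .$$
For small $c$, the Cauchy–Schwarz inequality and (4) now yield $\mathbb Ee^{cS(K)}\le e^{CV(K^3)}\le e^{C'V(K^1)}$. This proves Theorem 3. ∎

## 5. The upper bounds in Theorem 1

From now on, norms of forms refer to $\omega$. The symbols $V$ and $K^1$ keep their rescaled meaning. With $Z_0=X$, put
$$A_j(K)=\int_{Z_{j-1}\cap K}\big|\log|s_j|\big|\,\alpha_N^{m-j+1},\qquad A(K)=\sum_{j=1}^kA_j(K).$$

Take further independent Gaussian sections $t_j,\dots,t_m$. By (F4), $A_j(K)$ is the conditional expectation, given $s_1,\dots,s_j$, of
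$$\sum_{x\in K\cap Z_{j-1}\cap\{t_j=\dots=t_m=0\}}\big|\log|s_j(x)|\big| .$$
This sum has the same law as $\sum_{x\in Z_m\cap K}|\log|s_0(x)||$. Theorem 3 and the inequalities of Jensen and Hölder give $\mathbb Ee^{cA(K)}\le e^{CV(K^1)}$. Hence
$$\mathbb P(A(K)\ge\lambda)\le e^{-c\lambda}\qquad\text{for }\lambda\ge CV(K^1).\tag{9}$$

The Poincaré–Lelong formula on each $Z_{j-1}$ gives
$$[Z_k]-\Omega^k=\sum_{j=1}^kdd^c\big(\log|s_j|^2\,[Z_{j-1}]\big)\wedge\Omega^{k-j}.$$
Pair this with $\phi$ and use $\alpha_N\asymp N\omega$. Simultaneously for all $\phi$ with $\operatorname{supp}dd^c\phi\subset K$, we get
$$|D_N(\phi)|\le CN^{-m-1}\|dd^c\phi\|_\infty\,A(K).\tag{10}$$

**Part (a).** Take $K=X$ in (9) and (10), and note that $V(X)\asymp N^m$.

**Part (b).** Choose smooth functions $0\le f_-\le1_U\le f_+$ with $\int(f_+-f_-)\,\omega^m\le\varepsilon/2$. If $|D_N(U)|\ge\varepsilon$, then $|D_N(f_\pm\omega^{m-k})|\ge\varepsilon/2$ for one of the two signs. The first assertion follows from (a).

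If $\partial U$ is smooth, we can choose $f_\pm$ so that $|dd^cf_\pm|\le C\varepsilon^{-2}$, with $dd^cf_\pm$ supported in the closed $\varepsilon$-neighbourhood $K$ of $\partial U$ for $\omega$. For $\varepsilon\ge N^{-1/2}$ we have $V(K^1)\le C\varepsilon N^m$. By (10), the deviation forces $A(K)\ge c\varepsilon^3N^{m+1}$. So (9) applies once $\varepsilon^2N\ge C$.

**Part (c).** Choose $f\ge0$ supported in $B_\omega(x,r)$, with $\int f\omega^m\ge cr^{2m}$ and $|dd^cf|\le Cr^{-2}$. For $K=\operatorname{supp}f$ we have $V(K^1)\le C(Nr^2)^m$. By (10) with $\phi=f\omega^{m-k}$, a hole forces $A(K)\ge c(Nr^2)^{m+1}$. So (9) applies once $Nr^2\ge C$.

Using instead a cutoff equal to one on $B_\omega(x,r)$ and supported in $B_\omega(x,2r)$, the same argument gives
$$\mathbb P\big(\#(Z_m\cap B_\omega(x,r))\ge C(Nr^2)^m\big)\le e^{-c(Nr^2)^{m+1}}\qquad(N^{-1/2}\le r\le c).\tag{11}$$

## 6. The lower bounds in Theorem 1

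For these it is enough to constrain the single section $s_1$.

### 6.1. Holes

Put $R=r\sqrt N\ge1$. We first construct $F\in H_N$ with
$$\|F\|=1,\qquad|F|\ge\eta:=e^{-CR^2}\ \text{ on }B_\omega(x,r).\tag{12}$$

For every large integer $n$, apply (F1) and (1) with $n$ in place of $N$. The normalized reproducing kernel gives $g_n\in H^0(X,L^n)$ with
$$\sup|g_n|\le C,\qquad\int|g_n|^2(n\omega)^m\le C,\qquad|g_n|\ge\tfrac12\ \text{ on }B_\omega(x,c_1/\sqrt n),$$
where $0<c_1\le1$. For small $r$, write $N=n_1+\dots+n_l$ with $c_1^2/(4r^2)\le n_i\le c_1^2/r^2$. Then $l\le CR^2$. The product $\prod g_{n_i}$ has modulus at least $2^{-l}$ on $B_\omega(x,r)$. Its squared norm is at most $C^l(N/n_1)^m\le e^{CR^2}$. Normalizing it gives (12).

Decompose $s_1=s'+s''$ orthogonally, where $s''$ lies in the subspace of sections vanishing to order at least $\ell$ at $x$. The orthogonal complement has dimension at most $\ell^m$. In the chart (F2), the ball lies in $\{|z|\le C_2R\}$. The Schwarz lemma gives
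$$\sup_{|z|\le C_2R}|s''|\le2^{-\ell}e^{CR^2}\sup_{|z|\le2C_2R}|s''| .$$
By (1) and (F1), the supremum on the right has second moment at most $CR^{2m}$. Take $\ell=\lceil C_3R^2\rceil$ with $C_3$ large. Then $|s''|<\eta/2$ on the ball with probability at least $1/2$.

Independently, $\|s'\|\le c\eta$ with probability at least $(c'\eta^2/\ell^m)^{\ell^m}\ge e^{-CR^{2m+2}}$. On this event $|s'|<\eta/2$ everywhere. So the symmetric set
$$E=\{g\in H_N:\ |g|<\eta\text{ on }B_\omega(x,r)\}$$
has probability at least $e^{-CR^{2m+2}}$. By symmetry,
$$\mathbb P(F+E)=e^{-1}\int_E\cosh\big(2\operatorname{Re}\langle g,F\rangle\big)\,d\mathbb P(g)\ge e^{-1}\mathbb P(E).$$
Sections in $F+E$ have no zero in the ball. This completes (c).

### 6.2. Deviations

Let $\chi\le0$ be smooth with $\|\chi\|_{C^2}\le c_0$, where $c_0$ is so small that $dd^c\chi\ge-\omega/2$. Let $\mathbb Q$ be the law under which $s_1$ is standard Gaussian for the squared norm $\int|\cdot|^2e^{-N\chi}dV$, while the other sections are unchanged. For an orthonormal basis of this norm, put $\Pi^\chi=\sum|S_j^\chi|^2e^{-N\chi}$. Uniformly in $\chi$,
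$$c\le\Pi^\chi\le C.\tag{13}$$

Here is the standard argument for (13). Absorb the first-order Taylor polynomial of $N\chi$ into the frame of (F2). The total weight is then still $O(|z|^2)$, and the submean inequality gives the upper bound.

For the lower bound, multiply this frame by $\zeta(z/M)$, where $\zeta$ is a cutoff supported in the unit ball and equal to one near $0$. Correct it by Hörmander's theorem [De, Ch. VIII], with the additional weight $m\,\zeta(z/M)\log|z/M|^2$. This weight is nonpositive, and its curvature is at least $-CM^{-2}\Omega\ge-\Omega/4$ for a large fixed $M$. The correction vanishes at the centre. We obtain a holomorphic section of bounded norm whose value at the centre has length one, which proves (13).

Let $T_t\ge I$ be the Gram matrix of the norm with weight $e^{-tN\chi}$, in an orthonormal basis of $H_N$. Then $d\mathbb Q/d\mathbb P\le\det T_1$, and
$$\frac{d}{dt}\log\det T_t=N\int|\chi|\,\Pi^{t\chi}\,dV.$$
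Consequently
$$\frac{d\mathbb Q}{d\mathbb P}\le\exp\Big(CN^{m+1}\int|\chi|\,\omega^m\Big).\tag{14}$$

By (F4),
$$\mathbb E_{\mathbb Q}[Z_k]=(N\omega+Ndd^c\chi+dd^c\log\Pi^\chi)\wedge\alpha_N^{k-1}.$$
Integrate by parts, using that $\log\Pi^\chi$, $\log\Pi_N$, $dd^c\chi$ and $\alpha_N/N$ are bounded. This gives
$$\mathbb E_{\mathbb Q}D_N(\phi)=\int\chi\,\omega^{k-1}\wedge dd^c\phi+O\Big(\frac1N\int|dd^c\phi|\,\omega^m\Big).\tag{15}$$

The mass of $N^{-k}[Z_k]$ is constant, so $D_N(\phi)$ and $D_N(U)$ are bounded. If either has $\mathbb Q$-mean at least $2\varepsilon$, it is at least $\varepsilon$ with $\mathbb Q$-probability at least $c\varepsilon$.

**Part (a).** The top-degree form $\omega^{k-1}\wedge dd^c\phi$ is nonzero and has integral zero. So there is a smooth $\chi_0\le0$ whose integral against it equals $3$. Take $\chi=\varepsilon\chi_0$. For $C_\phi/N\le\varepsilon\le c_\phi$, the mean in (15) is at least $2\varepsilon$. By (14),
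$$\mathbb P(D_N(\phi)\ge\varepsilon)\ge c\varepsilon\, e^{-C\varepsilon N^{m+1}}.$$

**Part (b).** Let $d_U$ be the signed $\omega$-distance to $\partial U$, negative in $U$. Fix a smooth $g\le0$ supported in $(-1,1)$, with $g'(0)>0$ and with small $C^2$ norm. For small $\ell>0$ put $\chi=\ell^2g(d_U/\ell)$. Then $\|\chi\|_{C^2}\le c_0$ and $\int|\chi|\,\omega^m\le C\ell^3$. By Stokes' theorem,
$$\int_Udd^c\chi\wedge\omega^{m-1}=c_2\ell,\qquad c_2>0 .$$
The function $f_-$ from Section 5 satisfies $\int|dd^cf_-|\,\omega^m\le C/\varepsilon$. Applying (15) to $f_-\omega^{m-k}$ gives
$$\mathbb E_{\mathbb Q}D_N(U)\ge c_2\ell-C\varepsilon-\frac{C}{N\varepsilon}.$$
For $\varepsilon\ge N^{-1/2}$, this is at least $2\varepsilon$ when $\ell$ is a large fixed multiple of $\varepsilon$. By (14),
$$\mathbb P(D_N(U)\ge\varepsilon)\ge c\varepsilon\, e^{-C\varepsilon^3N^{m+1}}.$$

In both parts, the factor $c\varepsilon$ can be absorbed into the exponential in the stated range of $\varepsilon$. Theorem 1 is proved. ∎

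## 7. Proof of Theorem 2

Take $X=\mathbb P^m$ and $L=\mathcal O(1)$ with the Fubini–Study metric. After dilating the affine coordinate by $\sqrt N$, a Gaussian section is a constant multiple of
$$f^{(N)}(z)=\sum_{|\nu|\le N}\xi_\nu\Big(\frac{N!}{(N-|\nu|)!\,N^{|\nu|}}\Big)^{1/2}\frac{z^\nu}{\sqrt{\nu!}} .$$
Use the same coefficients for all $N$. By dominated convergence, $f_j^{(N)}\to f_j$ locally uniformly, almost surely. For large $N$, the ball $\{|z|<R\}$ is an $\omega$-ball of radius $r\asymp R/\sqrt N$.

If $f_1,\dots,f_k$ have no common zero in $\{|z|<R\}$, then the approximants eventually have none in $\{|z|<R/2\}$. Fatou's lemma and Theorem 1(c) give the upper bound on the hole probability.

If $f_1^{(N)}$ is zero-free in $\{|z|<R\}$ for infinitely many $N$, then so is $f_1$, by Hurwitz's theorem. The reverse Fatou lemma and Theorem 1(c) give the lower bound.

Finally let $k=m$ and $f=(f_1,\dots,f_m)$. The vector $f(0)$ is Gaussian and independent of $f-f(0)$. By Sard's theorem, all zeros of $f$ are therefore almost surely simple, and so they persist in the approximants. Given $t\ge CR^{2m}$, apply (11) to a concentric ball of radius $R'=c\,t^{1/(2m)}\ge R$ in the coordinate $z$. Fatou's lemma gives $\mathbb P(n(R)\ge t)\le e^{-ct^{1+1/m}}$. ∎

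## References

[AL] M. Ancona, T. Letendre, *Multijet bundles and application to the finiteness of moments for zeros of Gaussian fields*, arXiv:2307.10659.

[BB] R. Berman, S. Boucksom, *Growth of balls of holomorphic sections and energy at equilibrium*, Invent. Math. 181 (2010).

[BCLM] T. Bayraktar, D. Coman, B. Liu, G. Marinescu, *Asymptotic expansion of induced Grassmannian Chern forms and distribution of random degeneracy sets*, arXiv:2607.11489.

[BN] O. Bandtlow, S. Nivoche, *New solution of a problem of Kolmogorov on width asymptotics in holomorphic function spaces*, J. Eur. Math. Soc. 24 (2022).

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, 2012.

[Do] S. Donaldson, *Scalar curvature and projective embeddings, II*, Q. J. Math. 56 (2005).

[DS] T.-C. Dinh, N. Sibony, *Distribution des valeurs de transformations méromorphes et applications*, Comment. Math. Helv. 81 (2006).

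[F] S. Finski, *Metric entropy of the space of holomorphic functions*, arXiv:2607.18890.

[G] B. Guo, *Central limit theorems for common zeros via Bergman kernels*, arXiv:2603.04588.

[GS] L. Gass, M. Stecconi, *The number of critical points of a Gaussian field: finiteness of moments*, arXiv:2305.17586.

[GZ] V. Guedj, A. Zeriahi, *Degenerate Complex Monge–Ampère Equations*, EMS, 2017.

[KW] J. Kiefer, J. Wolfowitz, *The equivalence of two extremum problems*, Canad. J. Math. 12 (1960).

[LQR] D. Li, H. Queffélec, L. Rodríguez-Piazza, *A spectral radius type formula for approximation numbers of composition operators*, J. Funct. Anal. 267 (2014).

[Ni] A. Nishry, *Asymptotics of the hole probability for zeros of random entire functions*, IMRN (2010).

[NSV] F. Nazarov, M. Sodin, A. Volberg, *The Jancovici–Lebowitz–Manificat law for large fluctuations of random complex zeroes*, Comm. Math. Phys. 284 (2008).

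[ST] M. Sodin, B. Tsirelson, *Random complex zeroes, III. Decay of the hole probability*, Israel J. Math. 147 (2005).

[SZ] B. Shiffman, S. Zelditch, *Number variance of random zeros on complex manifolds*, Geom. Funct. Anal. 18 (2008).

[SZZ] B. Shiffman, S. Zelditch, S. Zrebiec, *Overcrowding and hole probabilities for random zeros on complex manifolds*, Indiana Univ. Math. J. 57 (2008); arXiv:0805.2598.

[W] H. Widom, *Rational approximation and n-dimensional diameter*, J. Approx. Theory 5 (1972).

[WX] H. Wu, S.-Y. Xie, *Hole probabilities of random zeros on compact Riemann surfaces*, arXiv:2406.19114.

[Ze] S. Zelditch, *Szegő kernels and a theorem of Tian*, IMRN (1998).

[Zh] J. Zhu, *Hole probabilities of SU(m+1) Gaussian random polynomials*, Anal. PDE 7 (2014).

[Zr] S. Zrebiec, *The zeros of flat Gaussian random holomorphic functions on $\mathbb C^n$, and hole probability*, Michigan Math. J. 55 (2007).
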